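\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{define}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Der}{Der}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\numberwithin{equation}{section}

\begin{document}

\title{Free arrangements are fibered or almost rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for free complex hyperplane arrangements of arbitrary rank $n$. Either the arrangement has a modular coatom, or it is almost rigid: apart from the hyperplanes through at most $c(n)$ points, it is defined over a field of transcendence degree at most $c(n)$. The constant does not depend on the number of hyperplanes.

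It follows that a free arrangement containing a certain number of very general hyperplanes, a number depending only on $n$, is supersolvable.

As an application, we solve asymptotically the problem of freeing a general arrangement, for which Bath obtained lower bounds from the Bernstein--Sato polynomial. The least number of hyperplanes that must be added to $d$ general hyperplanes in $\C^n$ to get a free arrangement is asymptotic to $2(d/2)^{2^{n-2}}$. For $n=3$ and large $d$ it equals $\binom{d-2}{2}$. Neither the intersection lattice nor the Bernstein--Sato polynomial determines this number.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cA$ be a central, essential arrangement of $N$ hyperplanes in $V=\C^n$, with reduced equation $f=\prod_{H\in\cA}l_H$. The arrangement is \emph{free} in the sense of Saito \cite{Saito} if the module $\Der(-\log f)$ of polynomial vector fields tangent to it is free. The degrees $1=d_1\le d_2\le\dots\le d_n$ of a homogeneous basis are its \emph{exponents}. A point $p\in\PP(V)$ is \emph{modular} if
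\begin{equation}\label{eqn-modular}
(H\cap H')+p\in\cA\quad\text{for all distinct }H,H'\in\cA\text{ not containing }p.
\end{equation}
These points are the modular coatoms of the intersection lattice, cf.\ \cite{BEZ}. Projection from such a point fibers the complement of $\cA$ over the complement of the arrangement $\cA_p$ in $V/p$ formed by the hyperplanes through $p$, cf.\ \cite{TeraoModular}. We say $\cA$ is \emph{supersolvable} if $n\le2$, or if it has a modular point $p$ with $\cA_p$ supersolvable. Supersolvable arrangements are free \cite{JambuTerao}.

Freeness makes many invariants computable. In \cite{Bath}, Bath showed that the roots of the Bernstein--Sato polynomial of a free arrangement are combinatorial; see \cite{GWX} for recent work on the Bernstein--Sato ideals. Much less is known about which arrangements are free. Terao's conjecture, that the intersection lattice decides this, has been verified for at most twenty complex lines by Anghel and Stan \cite{AnghelStan}. Tsujie has disproved it over $\mathbb{F}_{121}$, cf.\ \cite{Tsujie}. Yuzvinsky proved that freeness is an open condition on the realizations of a lattice \cite{Yuzvinsky}. Abe, Cuntz, Kawanoue, and Nozawa found one-parameter families of free arrangements that cannot be reached by addition and deletion \cite{ACKN}. We know of no general restriction in the literature on how a free arrangement can vary.

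We were led to this question by Section 5 of \cite{Bath}. Following the work of Mond and Schulze on other divisors \cite{MondSchulze}, Bath considers the \emph{freeing number}
\[
\mu(\cG)=\min\{|\cA|-|\cG| \mid \cA\supseteq\cG,\ \cA\text{ free}\},
\]
whose finiteness he credits to Yoshinaga. For tame $\cG$ he derives lower bounds from small roots of the Bernstein--Sato polynomial; these bounds are at most $n-2$. To do much better one needs information about \emph{all} free arrangements containing $\cG$, and so about all free arrangements.

\medskip

In Section 2 we use a rank bound of Dvir, Garg, Oliveira, and Solymosi \cite{DGOS} to control the field of definition of the hyperplanes that lie in many dependent triples. In Section 3 we apply this to free arrangements whose exponents have comparable size. Rank three is the delicate case, and it requires an argument about growth in the affine group.

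In Section 4 we show that a gap in the exponents yields a foliation by linear subspaces. Outside a degenerate case, the leaves share an axis and inherit free arrangements. This gives our main result, Theorem \ref{thm-structure}:

\begin{thm}\label{thm-intro structure}
For every $n$ there is a constant $c(n)$ such that each essential, free arrangement $\cA$ in $\C^n$ satisfies at least one of the following:
\begin{enumerate}[(a)]
\item $\cA$ has a modular point;
\item there are at most $c(n)$ points of $\PP(V)$, and a field $K\subseteq\C$ of transcendence degree at most $c(n)$ over $\Q$, such that every hyperplane of $\cA$ containing none of these points is defined over $K$.
\end{enumerate}
\end{thm}

Alternative (a) is needed because every arrangement lies in a supersolvable one. The exceptional points in (b) are needed by Example \ref{ex-points needed}.

In Section 5 we deduce that a bounded number of very general hyperplanes dictates the structure of a free arrangement, however many other hyperplanes it has. The following is Theorem \ref{thm-supersolvable}; the basic case is $\Sigma=\PP(V^*)$.

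\begin{thm}
For every $n$ there is a constant $D(n)$ with the following property. Let $\Sigma\subseteq\PP(V^*)$ be an irreducible variety that spans $\PP(V^*)$. Then every free arrangement containing $D(n)$ very general members of $\Sigma$ is supersolvable.
\end{thm}

In particular the complement of such an arrangement is a $K(\pi,1)$, and Terao's conjecture holds for its lattice. We then return to the freeing number and prove in Theorem \ref{thm-freeing} that it is doubly exponential in the rank:

\begin{thm}
Fix $n\ge3$. If $\cG$ is a Zariski general arrangement of $d$ hyperplanes in $\C^n$, then as $d\to\infty$
\[
\mu(\cG)=2\left(\frac d2\right)^{2^{n-2}}\bigl(1+O(1/d)\bigr).
\]
The same formula gives the maximum of $\mu$ over all essential arrangements of $d$ hyperplanes. If $n=3$ and $d$ is large, then $\mu(\cG)=\binom{d-2}{2}$.
\end{thm}

Consequently neither the lattice nor the Bernstein--Sato polynomial determines $\mu$, cf.\ Corollary \ref{cor-not combinatorial}. The closest earlier result we know is due to Kabat \cite{Kabat}, who showed that the number of lines needed to make a line arrangement \emph{supersolvable} is not combinatorial.

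We do not decide Terao's conjecture. Our results show only that a complex counterexample of minimal rank satisfies (b), cf.\ Remark \ref{rmk-Terao}. The constants we obtain are large, and we have not tried to optimize them.

\section{Fields of Definition and Dependent Triples}

Here we fix terminology, record the facts about freeness that we use, and prove a rigidity statement that is valid for every arrangement.

\subsection{Conventions and Standard Facts} \text{ }

All arrangements are central and reduced. An \emph{edge} is an intersection of hyperplanes of $\cA$. A \emph{point} is a point of $\PP(V)$, which we identify with a line in $V$. A vector field has degree $e$ if its coefficients are forms of degree $e$. Thus the Euler derivation $E$ has degree one.

\begin{define}
An arrangement is \emph{covered} by a set of points if each of its hyperplanes contains one of them. It is \emph{$c$-almost rigid} if there are at most $c$ points, and a field $K\subseteq\C$ of transcendence degree at most $c$, such that each hyperplane containing none of the points is defined over $K$.
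\end{define}

\begin{convention}\label{conv-bounded}
\emph{Bounded} and \emph{large} are meant in terms of $n$ and of the real parameters in the statement at hand. A \emph{small field} is a subfield of $\C$ of bounded transcendence degree, and \emph{almost rigid} means $c$-almost rigid for a bounded $c$. Adjoining boundedly many numbers keeps a field small, so we may change coordinates freely. Since $\cA$ is covered by $N=|\cA|$ points, we may also assume $N$ is large when proving almost rigidity.
\end{convention}

\begin{remark}\label{rmk-standard}
We use the following results; see also \cite{OrlikTerao}.
\begin{enumerate}[(a)]
\item (Saito's criterion \cite{Saito}.) Elements $\theta_1,\dots,\theta_n$ of $\Der(-\log f)$ form a basis if and only if their determinant is a nonzero constant times $f$. Hence $\sum d_i=N$. For essential, free $\cA$ we always take $\theta_1=E$.
\item If $\cA$ is free, then so is the arrangement of its hyperplanes containing a given subspace.
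\item (Terao \cite{TeraoFactor}.) The characteristic polynomial of a free arrangement is $\prod(t-d_i)$.
\item (Ziegler \cite{Ziegler}.) For an edge $Y$ of codimension two, let the \emph{multiplicity} $m_Y$ be the number of hyperplanes containing it. Suppose $\cA$ is free and essential and $H\in\cA$. For each such $Y\subseteq H$ let $l_Y$ define $Y$ in $H$. Then the vector fields $\xi$ on $H$ with $\xi(l_Y)\in(l_Y^{m_Y-1})$ for all $Y$ form a free module with exponents $d_2,\dots,d_n$.
\end{enumerate}
\end{remark}

\begin{define}
For $H\in\cA$ let $n_H$ be the number of codimension two edges $Y\subseteq H$. The \emph{excess} of $H$ is the sum over these edges
\[
e(H)=\sum_{Y\subseteq H}(m_Y-2)=N-1-n_H .
\]
\end{define}

\begin{lemma}\label{lemma-excess} \text{\normalfont (Compare to \cite{Abe})}
If $\cA$ is essential and free, then $e(H)\ge d_2-1$ for every $H\in\cA$.
\end{lemma}

\begin{proof}
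The Euler derivation of $H$ times $\prod_Y l_Y^{m_Y-2}$ is a nonzero element of degree $e(H)+1$ in the module of Remark \ref{rmk-standard}(d).
\end{proof}

\subsection{A Rank Bound} \text{ }

Assume $n\ge3$ and fix $0<\gamma<1$.

\begin{define}
A codimension two edge $Y$ is \emph{heavy} if $m_Y\ge\gamma N/6$, and \emph{light} otherwise. Let $\lambda(H)$ be the number of $H'\in\cA\setminus\{H\}$ such that $H\cap H'$ is light and has multiplicity at least three.
\end{define}

Note that $\lambda(H)$ is at least the contribution of the light edges to $e(H)$.

\begin{lemma}\label{lemma-few heavy}
Let $\epsilon>0$. For $N$ large, fewer than $2/\epsilon$ codimension two edges have multiplicity at least $\epsilon N$. In particular fewer than $12/\gamma$ are heavy.
\end{lemma}

\begin{proof}
Two distinct codimension two edges lie in at most one common hyperplane. So $s=\lceil2/\epsilon\rceil$ such edges would involve at least $s\epsilon N-\binom s2>N$ hyperplanes.
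\end{proof}

The next statement is the main theorem of \cite{DGOS} for blocks of size $1\times2$.

\begin{thm}[Dvir--Garg--Oliveira--Solymosi]\label{thm-DGOS}
Consider a complex matrix partitioned into $1\times2$ blocks, with $s$ block columns. Suppose that:
\begin{enumerate}[(i)]
\item each row has at most $q$ nonzero blocks;
\item any two block columns are simultaneously nonzero in at most $t$ rows;
\item each block column contains $k$ nonzero blocks, at most $k/2$ of which are proportional to any given vector.
\end{enumerate}
Then the kernel has dimension at most $2s\big/\bigl(1+\frac{k}{2t(q-1)}\bigr)$.
\end{thm}

In loc.\ cit.\ this is applied to the rigidity matrix of a system of collinear triples. We do the same, choosing the triples by means of Latin squares as in \cite{BDWY}.

\begin{prop}\label{prop-core}
Every arrangement $\cA$ in $\C^n$ has a subset $\cR$, defined over a field of transcendence degree at most $48n/\gamma$, such that
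\[
\sum_{H\in\cA\setminus\cR}\lambda(H)\le\gamma N^2 .
\]
\end{prop}

\begin{proof}
Every set of $m\ge3$ elements carries an idempotent Latin square $\circ$. Among the triples $\{i,j,i\circ j\}$, indexed by the ordered pairs $i\ne j$, each element occurs $3(m-1)$ times and each pair occurs six times. Apply this to the hyperplanes through each light edge of multiplicity at least three. We get a multiset of dependent triples in which $H$ occurs $3\lambda(H)$ times and every pair occurs at most six times.

As long as some hyperplane lies in fewer than $\gamma N$ of the remaining triples, remove it together with those triples. Let $\cR$ be the set of hyperplanes that survive. At most $\gamma N^2$ triples are removed, and they include all triples with a member outside $\cR$. This gives the inequality.

Regard hyperplanes as points of $\PP(V^*)$. Choose rational affine coordinates $u_1,\dots,u_{n-1}$ on a chart containing $\cA$. We may arrange that each projection $(u_1,u_j)$, $j\geq 2$, keeps distinct points of $\cA$ distinct and non-collinear triples non-collinear. Fix $j$, let $v_H\in\C^2$ be the image of $H$, and let $K_j$ be generated by the coordinates of the $v_H$ with $H\in\cR$. A surviving triple has collinear images $v,v',v''$. Differentiating this relation, we see that every derivation $\partial:K_j\to\C$ satisfies
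\[
\det(\partial v,\,v'-v'')+\det(\partial v',\,v''-v)+\det(\partial v'',\,v-v')=0 .
\]
These are linear equations in the vectors $\partial v_H$, and those vectors determine $\partial$.

The matrix of the equations satisfies Theorem \ref{thm-DGOS} with $q=3$, $t=6$, and $k=\lceil\gamma N\rceil$. Indeed, proportional nonzero blocks in one column come from a single light edge, so there are fewer than $\gamma N/2$ of them. Hence the derivations $K_j\to\C$ form a space of dimension at most $48/\gamma$. This dimension is the transcendence degree of $K_j$. The compositum of the $K_j$ is the desired field.
\end{proof}

\section{Free Arrangements with Comparable Exponents}

Throughout this section $0<\delta<1$ is fixed. We study essential, free arrangements with $d_2\ge\delta N$. By Lemma \ref{lemma-excess}, each of their hyperplanes has excess at least $\delta N-1$.

\subsection{Rank at Least Four} \text{ }

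\begin{prop}\label{prop-rank four}
If $n\ge4$, then every essential, free arrangement with $d_2\ge\delta N$ is almost rigid.
\end{prop}

\begin{proof}
Put $\gamma=\delta^2/16$ and $h=12/\gamma$. Let $\cR$ and its small field $K$ be given by Proposition \ref{prop-core}. We work in $\PP(V^*)$, where hyperplanes become points and heavy edges become \emph{heavy lines}. There are at most $h$ heavy lines. Let $\cE$ consist of the members of $\cA\setminus\cR$ lying on no heavy line. Each of them has $\lambda(H)\ge e(H)\ge\delta N/2$, so $|\cE|\le\delta N/8$.

Call a plane \emph{rich} if it contains a heavy line $\ell$ and at least $\delta N/(8h)$ members of $\cA$ off $\ell$. There are at most $8h^2/\delta$ rich planes. Since $n\ge4$, heavy lines and rich planes are proper subspaces of $\PP(V^*)$. So the members of $\cA$ on any one of them are covered by a single point of $\PP(V)$. It is therefore enough to show that each $L\in\cA$ on no heavy line and no rich plane is defined over $K$.

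Suppose not. Then $L$ lies on at most one line defined over $K$, and that line is not heavy. Discard the following members of $\cA$:
\begin{enumerate}[(i)]
\item those in $\cE$;
\item those on the line through $L$ defined over $K$, if there is one;
\item for each heavy line $\ell$, those in the plane $\langle L,\ell\rangle$ but off $\ell$.
\end{enumerate}
Each of the three groups has at most $\delta N/8$ members.

Suppose $H,H',L$ are distinct and collinear, and neither $H$ nor $H'$ was discarded. By (ii), $H$ and $H'$ are not both in $\cR$. So by (i) one of them, say $H$, lies on a heavy line $\ell$. Then $H'\in\langle L,\ell\rangle\setminus\ell$, contrary to (iii). Thus each line through $L$ contains at most one other member that was not discarded. It follows that $e(L)\le3\delta N/8$, a contradiction.
\end{proof}

\subsection{Line Arrangements Close to Two Pencils} \text{ }

For the rest of the section $n=3$. We view $\cA$ as a set of lines in $\PP^2$ and write its exponents as $(1,a,b)$, so that $a\le b$ and $a+b=N-1$. The codimension two edges are the \emph{multiple points}. For a multiple point $p$ define
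\[
z_p=\sum_q(m_q-1),
\]
where $q$ runs over the multiple points lying on no line of $\cA$ through $p$. Then $p$ is modular exactly when $z_p=0$.

\begin{lemma}\label{lemma-zp} \text{\normalfont (Compare to \cite{Dimca})}
If $\cA$ is essential and free, then
\[
z_p=(a+1-m_p)(b+1-m_p).
\]
If $p$ is not modular, then $m_p\le a$.
\end{lemma}

\begin{proof}
By Remark \ref{rmk-standard}(c), the sum of $m_q-1$ over all multiple points is $ab+a+b$. The point $p$ contributes $m_p-1$. The other points on any one line of $\cA$ through $p$ contribute $N-m_p$. Subtracting gives the formula. A line $H\in\cA$ missing $p$ satisfies $m_p\le n_H\le N-a=b+1$ by Lemma \ref{lemma-excess}. So the second factor is nonnegative, and $z_p>0$ forces $m_p\le a$.
\end{proof}

When nearly all lines belong to two pencils, $\cA$ can have too few dependent triples at light points for Proposition \ref{prop-core} to be of use. We remedy this by composing the remaining lines, viewed as maps from one pencil to the other.

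\begin{lemma}\label{lemma-two pencils}
Let $\cA$ be an essential, free line arrangement with no modular point. Suppose $p\ne q$ are points and the set $\cT\subseteq\cA$ of lines containing neither has at most $N/100$ elements. Then $\cT$ is defined over a small field.
\end{lemma}

\begin{proof}
We may assume $t=|\cT|\ge1$ and $N$ is large. Choose affine coordinates with $p$ and $q$ at infinity so that the affine lines of $\cA$ through $p$ are $x=\alpha$, $\alpha\in I$, and those through $q$ are $y=\beta$, $\beta\in J$. We may assume $|I|\ge|J|$, so $|I|\ge N/3$. Each $L\in\cT$ is the graph of an invertible affine map $\varphi$, with which we identify it. Lemmas \ref{lemma-excess} and \ref{lemma-zp} give
\[
|I|+|J|-|\varphi(I)\cap J|\le n_L\le N-a\le N-m_p=|J|+t .
\]
Hence $|\varphi(I)\cap J|\ge|I|-t$. For $\varphi,\psi\in\cT$ we get
\[
|\varphi(I)\cap\psi(I)|\ge2(|I|-t)-|J|\ge|I|-2t .
\]

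Let $\Gamma=\{\varphi^{-1}\psi\mid\varphi,\psi\in\cT\}$. This set is symmetric, contains the identity, and has at least $t$ elements. Since $\cT\subseteq\varphi\Gamma$ for any $\varphi\in\cT$, it suffices to define $\Gamma$ over a small field. A finite group of affine maps has a common fixed point, and its multipliers are roots of unity. So we may assume $\Gamma$ generates an infinite group.

Put $j=\lfloor|I|/(20t)\rfloor$. Because $|I|/(20t)>1$, we have $j\ge|I|/(40t)$. The quantity $|g(I)\setminus I|$ is subadditive under composition and is at most $2t$ on $\Gamma$. Therefore
\begin{equation}\label{eqn-almost invariant}
|g(I)\setminus I|\le|I|/10\quad\text{for all }g\in\Gamma^j .
\end{equation}
For $0\le i<j/3$ choose an element $g_i$ of word length $3i$ with respect to $\Gamma$. The sets $g_i\Gamma$ are disjoint and lie in $\Gamma^j$. So $|\Gamma^j|\ge jt/3\ge|I|/120$. Select $\Gamma'\subseteq\Gamma^j$ of size $\lceil|I|/120\rceil$.

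Now form an auxiliary arrangement from the graphs of the elements of $\Gamma'$ and the lines $x=\alpha$ and $y=\alpha$ for $\alpha\in I$. It has at most $3|I|$ lines. Apply Proposition \ref{prop-core} to it with $\gamma=10^{-5}$. Let $I'$ be the set of $\alpha\in I$ for which the line $x=\alpha$ is not in $\cR$.

By \eqref{eqn-almost invariant}, each $g\in\Gamma'$ sends at least $|I'|-|I|/10$ elements $\alpha\in I'$ into $I$. The corresponding points $(\alpha,g(\alpha))$ have multiplicity at least three, and all but at most $12/\gamma$ of them are light. At each light one, the graph of $g$ is counted by $\lambda(\{x=\alpha\})$. Thus
\[
\frac{|I|}{120}\left(|I'|-\frac{|I|}{10}-\frac{12}{\gamma}\right)\le9\gamma|I|^2 ,
\]
which gives $|I'|\le|I|/5$ for $N$ large.

The set $I\setminus I'$ lies in a small field. By \eqref{eqn-almost invariant}, each $g\in\Gamma$ maps at least $|I|/2\ge2$ of its elements back into it. An affine map is determined by two values, so $g$ is defined over that field.
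\end{proof}

\subsection{Rank Three} \text{ }

\begin{prop}\label{prop-rank three}
An essential, free line arrangement with $a\ge\delta N$ has a modular point or is almost rigid.
\end{prop}

\begin{proof}
Suppose there is no modular point. By Lemma \ref{lemma-two pencils} we may assume that, for any two distinct points, more than $N/100$ lines contain neither. Put $\eta=\delta^2/8000$ and $\gamma=\eta\delta/16$, and take $\cR$ from Proposition \ref{prop-core}. Call a multiple point \emph{dominant} if its multiplicity is at least $a-\eta N$. Dominant points are heavy, and Lemma \ref{lemma-few heavy} shows there are fewer than $4/\delta$ of them.

\emph{Claim}: There is a point $p_0$ such that the set $\cE$ of lines in $\cA\setminus\cR$ missing $p_0$ has at most $\delta N/4$ elements.

Only boundedly many lines contain two heavy points. Consider next a line $H$ with at most one heavy point and no dominant point. Since $e(H)\ge a-1$, we have $\lambda(H)\ge\eta N$. So at most $\gamma N/\eta=\delta N/16$ such lines are outside $\cR$. This proves the claim if there is at most one dominant point.

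Otherwise, let $q$ be any dominant point and let $p\neq q$ be another. Let $H$ be a line whose only heavy point is $q$, and let $L$ be one of the more than $N/100$ lines missing both $p$ and $q$. The point $H\cap L$ is light. If its multiplicity is at least three, then $L$ is counted by $\lambda(H)$. If not, it is a double point counted by $z_p$. By Lemma \ref{lemma-zp}, $z_p\le(\eta N+1)N$. So the number $s$ of such lines $H$ outside $\cR$ satisfies
\[
sN/100\le\gamma N^2+z_p\le2\eta N^2 .
\]
Summing over $q$ accounts for at most $800\eta N/\delta=\delta N/10$ lines. The claim follows, in this case for any $p_0$.

Let $K$ be any field over which $\cR$ and $p_0$ are defined. Suppose some $L\in\cA$ contains neither $p_0$ nor a heavy point, and is not defined over $K$. At most one point of $L$ is defined over $K$, and it contributes less than $\delta N/4$ to $e(L)$. Every other point of $L$ lies on at most one line defined over $K$, and on at most one line through $p_0$. Hence
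\[
\delta N-1\le e(L)\le\delta N/4+|\cE|+w,
\]
where $w$ counts the lines of $\cA$ through $p_0$ that are not defined over $K$ but meet $L$ on a line defined over $K$. So $w\ge\delta N/4$. All these $w$ lines are defined over $K(L)$.

Start with a small field and replace $K$ by $K(L)$ whenever such an $L$ exists. The bound on $w$ shows that this happens at most $4/\delta$ times. We end with a small field over which every line missing $p_0$ and the heavy points is defined.
\end{proof}

\section{Gaps in the Exponents and the Structure Theorem}

We now reduce the general case to Section 3. Besides being a Lie algebra, $\Der(-\log f)$ is closed under the directional derivative $\nabla_\theta\theta'=\sum_i\theta(\theta'(x_i))\partial_i$. This holds because $(\nabla_\theta\theta')(l)=\theta(\theta'(l))$ for every linear form $l$. In rank three, this observation underlies the classical bound on the number of invariant lines of a foliation by means of its inflection curve, cf.\ \cite{Pereira}.

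\subsection{The Foliation Attached to a Gap} \text{ }

Let $U\subseteq V$ be the complement of $\cA$. For a subspace $\Lambda$ meeting $U$, write $\cA^\Lambda$ for the arrangement in $\Lambda$ formed by the \emph{traces} $H\cap\Lambda$.

\begin{prop}\label{prop-gap}
Let $\cA$ be essential and free, and suppose $d_{k+1}>nd_k$ for some $2\le k\le n-1$. If $\cA$ is not covered by $2n$ points, then there is a subspace $X$ of dimension $k-1$ such that:
\begin{enumerate}[(a)]
\item if $Y$ is an edge with $Y\not\subseteq X$ and $X+Y\ne V$, then some hyperplane of $\cA$ contains $X+Y$;
\item for general $x\in V$ and $\Lambda=X+\C x$, the arrangement $\cA^\Lambda$ is essential and free with exponents $d_1,\dots,d_k$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a homogeneous basis $E=\theta_1,\dots,\theta_n$ and let $M$ be the direct summand generated by $\theta_1,\dots,\theta_k$. It contains every logarithmic derivation of degree at most $nd_k$. For $x\in U$ let $\Lambda_x$ be the span of $\theta_1(x),\dots,\theta_k(x)$. This subspace has dimension $k$ and contains $x$.

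\emph{Step 1: The leaves are linear.}
For $i,j\le k$ the field $\nabla_{\theta_i}\theta_j$ has degree less than $2d_k$, so it lies in $M$. Therefore the distribution $x\mapsto\Lambda_x$ is involutive. Moreover $\pi=\theta_1\wedge\dots\wedge\theta_k$ has the property that each $\nabla_{\theta_i}\pi$, $i\leq k$, is a multiple of $\pi$. So $\Lambda_y$ is constant along the integral manifold through $x$, and that manifold is open in $x+\Lambda_x=\Lambda_x$. In particular $\theta_1,\dots,\theta_k$ are everywhere tangent to $\Lambda_x$.

\emph{Step 2: The foliation has equations of degree one.}
Call $H$ and $H'$ \emph{equivalent} if $M$ kills $l_H/l_{H'}$. Equivalent hyperplanes have the same trace on every $\Lambda_x$, and for general $x$ the converse holds. The determinant of $\theta_1,\dots,\theta_k$ on $\Lambda_x$ is a nonzero form of degree at most $kd_k$ that vanishes on each trace. So there are at most $kd_k$ equivalence classes.

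Among the ratios of equivalent forms, choose a maximal family $l_1/l_1',\dots,l_r/l_r'$ with linearly independent differentials. Put $\omega_j=l_j'\,dl_j-l_j\,dl_j'$. These forms kill $M$, so $r\le n-k$. By Cramer's rule, their common kernel over the function field is spanned by vector fields $\xi$ of degree $r$.

Such a $\xi$ kills every ratio of equivalent forms. It is therefore tangent to each hyperplane whose class has at least two elements. Multiplying $\xi$ by the equations of the remaining hyperplanes gives a logarithmic derivation of degree at most $kd_k+n-k\le nd_k$, and hence an element of $M$. So the kernel has dimension $k$, and $r=n-k$.

Let $\sigma$ be a nonzero maximal minor of the coefficients of the $\omega_j$; it has degree $n-k$. Over $\{\sigma\ne0\}$, the spaces $\Lambda_y=\bigcap_j\ker\omega_j(y)$ extend our distribution to a subbundle.

\emph{Step 3: A transversality statement.}
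Let $\Omega$ be any Zariski open set over which the distribution extends to a subbundle. Call $H\in\cA$ \emph{invariant} if $\Lambda_y\subseteq H$ for all $y\in H\cap\Omega$. Suppose $y\in\Omega$ lies on no invariant hyperplane, and let $Y$ be the smallest edge containing $y$. We claim
\begin{equation}\label{eqn-transversal}
Y+\Lambda_y=V .
\end{equation}

Near $y$ choose a frame of the tangent bundle whose first $k$ members span the subbundle. In this frame the matrix of $\theta_1,\dots,\theta_n$ is block triangular. Its diagonal blocks $P$ and $Q$ satisfy $\det P\det Q=f$ up to a unit. Let $H\in\cA$ contain $y$. At a general $y'\in H$, the vectors $\theta_1(y'),\dots,\theta_k(y')$ lie in $H\cap\Lambda_{y'}\ne\Lambda_{y'}$. So $l_H$ divides $\det P$. As $f$ is reduced, $\det Q$ is a unit at $y$. Thus $\theta_{k+1}(y),\dots,\theta_n(y)$ span $V/\Lambda_y$. They lie in $Y$, which proves \eqref{eqn-transversal}.

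\emph{Step 4: The leaves have a common axis.}
Take $\Omega=\{\sigma\ne0\}$ and a general $x\in U\cap\Omega$. For $y\in\Lambda_x\cap\Omega$ we have $\Lambda_y=\Lambda_x$. Hence $\sigma$ vanishes on the trace of every invariant hyperplane. The invariant hyperplanes therefore belong to at most $n-k$ classes. Let $W_i\subseteq V^*$ be the span of the forms in the $i$-th of these classes. The restriction $W_i\to\Lambda_x^*$ has rank one, so $\dim W_i\le n-k+1$.

Suppose $\dim W_i\le n-k$ for all $i$. We choose $H_1,\dots,H_k\in\cA$ in turn, writing $Y_0=V$ and $Y_j=H_1\cap\dots\cap H_j$. We require that $H_j$ contain none of the following:
\begin{enumerate}[(i)]
\item $Y_{j-1}$;
\item the subspaces $Y_{j-1}\cap W_i^\perp$, which have dimension at least $k-j+1$;
\item the hyperplanes of $Y_{j-1}$ on which $\sigma$ vanishes.
\end{enumerate}
By (iii), $\sigma$ remains nonzero on $Y_j$ at every stage. So the list has at most $2(n-k)+1$ members, all of them nonzero. Since $\cA$ is not covered by $2n$ points, the choice is possible.

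By (i), $Y_k$ has codimension $k$. By (ii), the span of $l_{H_1},\dots,l_{H_k}$ meets each $W_i$ trivially, so $Y_k$ lies in no invariant hyperplane. Thus \eqref{eqn-transversal} applies to a general $y\in Y_k$. But $Y_k$ and $\Lambda_y$ have complementary dimensions and both contain $y\ne0$. This is a contradiction.

So some $W_i$ has dimension $n-k+1$. Put $X=W_i^\perp$. For every $x\in U$ the restriction $W_i\to\Lambda_x^*$ has rank one, and hence $\Lambda_x^\perp\subseteq W_i$. That is, $X\subseteq\Lambda_x$. As $X$ lies in a hyperplane $H_0\in\cA$, we conclude $\Lambda_x=X+\C x$.

\emph{Step 5: Conclusion.}
Now use Step 3 with $\Omega=V\setminus X$. The invariant hyperplanes are those containing $X$. So (a) follows from \eqref{eqn-transversal} at a general point of $Y$.

For (b), subtract multiples of $E$ so that $\theta_2,\dots,\theta_k$ kill $l_{H_0}$. They then take values in $X$. Let $\Delta$ be their determinant with respect to a basis of $X$, and let $g$ be the product of the $l_H$ with $X\not\subseteq H$. Then $\Delta$ divides $f$ by Saito's criterion. Also $g$ divides $\Delta$, since along $H$ these fields take values in $H\cap X$.

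For $v\in X$ the derivation $g\partial_v$ is logarithmic, is tangent to the leaves, and kills $l_{H_0}$. So it is a polynomial combination of $\theta_2,\dots,\theta_k$. Hence $\Delta$ divides $g^{k-1}$, and we deduce $\Delta=g$ up to a constant.

For general $x$, distinct hyperplanes not containing $X$ have distinct traces on $\Lambda$. So $l_{H_0}g$ restricts to a reduced equation of $\cA^\Lambda$. Up to a constant it is the determinant of $\theta_1,\dots,\theta_k$ on $\Lambda$, and Saito's criterion gives freeness. The exponents are positive, so $\cA^\Lambda$ is essential.
\end{proof}

\subsection{The Structure Theorem} \text{ }

\begin{thm}\label{thm-structure}
For every $n$ there is a constant $c(n)$ such that each essential, free arrangement in $\C^n$ has a modular point or is $c(n)$-almost rigid.
\end{thm}

\begin{proof}
For $n\le2$ there is always a modular point. So assume $n\ge3$ and that $\cA$ is not covered by $2n$ points. Let $k\ge2$ be the least index such that $k=n$ or $d_{k+1}>nd_k$. Then $d_k\le n^{k-2}d_2$, and therefore
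\[
d_2\ge\delta(d_1+\dots+d_k)\quad\text{for }\delta=n^{1-n}.
\]
If $k=n$, Propositions \ref{prop-rank four} and \ref{prop-rank three} finish the proof. Otherwise take $X$ from Proposition \ref{prop-gap}. If $k=2$, then $X$ is a point, and part (a) of that proposition says it is modular. So assume $3\le k<n$.

For general $x$ and $\Lambda=X+\C x$, all $H,H',H''\in\cA$ satisfy:
\begin{equation}\label{eqn-lifting}
\begin{gathered}
\text{if }l_H,l_{H'}\text{ are independent on }X\text{ and }H''\supseteq H\cap H'\cap\Lambda,\\
\text{then }H''\supseteq H\cap H' .
\end{gathered}
\end{equation}
Indeed, at most one form $l_{H''}-\alpha l_H-\beta l_{H'}$ vanishes on $X$. If that form is nonzero, it does not vanish at a general $x$.

Choose general $x_1,\dots,x_{n-k+1}$ giving a basis of $V/X$, and put $\Lambda_i=X+\C x_i$. Suppose first that every $\cA^{\Lambda_i}$ is almost rigid. Take all their exceptional points together with one point of $X$. A hyperplane of $\cA$ missing these points is spanned by its traces on the $\Lambda_i$. Those traces are all defined over one small field. So $\cA$ is almost rigid.

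By Propositions \ref{prop-rank four} and \ref{prop-rank three}, the only other possibility is that $k=3$ and $\cA^\Lambda$ has a modular point $p$ for some $\Lambda=\Lambda_i$. Call two hyperplanes not containing $X$ \emph{parallel} if they meet $X$ in the same point. Let $H,H'$ be non-parallel hyperplanes containing neither $X$ nor $p$. Modularity in $\Lambda$ and \eqref{eqn-lifting} give
\begin{equation}\label{eqn-nonparallel}
(H\cap H')+p\in\cA .
\end{equation}

Suppose $p\subseteq X$. For distinct parallel $H,H'$ missing $p$, the edge $Y=H\cap H'$ is not contained in $X$, and $X+Y$ is a hyperplane. So \eqref{eqn-nonparallel} holds for these pairs as well, by Proposition \ref{prop-gap}(a). Thus $p$ is a modular point of $\cA$.

Finally suppose $p\not\subseteq X$. A hyperplane of $\cA$ through $p$ cannot contain $X$, since it would then contain $\Lambda$. Distinct hyperplanes through $p$ have distinct traces, so they are not parallel. By \eqref{eqn-lifting} they all contain one codimension two edge $Z$. Fix $H\in\cA$ containing neither $X$ nor $p$, and let $H'\in\cA$ contain neither $p$ nor the point $H\cap X$. By \eqref{eqn-nonparallel}, $l_{H'}$ is a combination of $l_H$ and a form vanishing on $Z$. So $H'$ contains $H\cap Z$, which is nonzero because $n\ge4$. Hence three points cover $\cA$, contrary to our assumption.
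\end{proof}

Iterating the theorem shows that all but boundedly many parameters of a free arrangement come from modular points of its localizations.

\begin{cor}
Let $\cA$ be a free arrangement in $\C^n$. There are a small field $K$ and boundedly many pairs $(Y_i,p_i)$ with the following properties. Each $Y_i$ is an edge, and $p_i$ is a modular point of the arrangement in $V/Y_i$ formed by the hyperplanes containing $Y_i$. Every hyperplane of $\cA$ not defined over $K$ contains some $Y_i$ and misses the corresponding $p_i$.
\end{cor}

\begin{proof}
We induct on the rank and may assume $\cA$ is essential. If $p$ is a modular point, take the pair $(0,p)$ and apply the induction hypothesis to $\cA_p$. If there is none, apply it to $\cA_q$ for each exceptional point $q$ given by Theorem \ref{thm-structure}.
\end{proof}

\begin{example}\label{ex-points needed}
Let $s\ge2$ and $P(x)=\prod_{i=1}^s(x^2-\alpha_iz^2)$, where the $\alpha_i$ are algebraically independent. Consider $f=z(x^2-y^2)P(x)P(y)$. By Saito's criterion,
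\[
E,\qquad xP(x)\partial_x+yP(y)\partial_y,\qquad yP(x)\partial_x+xP(y)\partial_y
\]
is a basis of $\Der(-\log f)$. The exponents are $(1,2s+1,2s+1)$ and no point has multiplicity $2s+2$. So by Lemma \ref{lemma-zp} there is no modular point. In any coordinates, a field of definition has transcendence degree at least $s-9$. Hence the exceptional points in Theorem \ref{thm-intro structure}(b) cannot be omitted.
\end{example}

\begin{remark}\label{rmk-Terao}
If $p$ is modular, then $\cA$ is free exactly when $\cA_p$ is. To see this, add the hyperplanes missing $p$ one at a time. Each restriction is isomorphic to $\cA_p$, so the addition theorem of \cite{OrlikTerao} applies. Modularity is a property of the lattice. So in a complex counterexample to Terao's conjecture of minimal rank $n$, the free arrangement has no modular point and is $c(n)$-almost rigid.
\end{remark}

\section{Freeing General Arrangements}

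\subsection{Very General Hyperplanes Force Supersolvability} \text{ }

\begin{define}
Let $K\subseteq\C$ be algebraically closed and let $\Sigma\subseteq\PP(V^*)$ be an irreducible variety defined over $K$. Members $H_1,\dots,H_d$ of $\Sigma$ are \emph{independent over $K$} if $K(H_1,\dots,H_d)$ has transcendence degree $d\dim\Sigma$ over $K$.
\end{define}

For countable $K$, a very general $d$-tuple is independent.

\begin{lemma}\label{lemma-discard}
Let $K'\supseteq K$ be algebraically closed, of transcendence degree $t$ over $K$. If $H_1,\dots,H_d$ are independent over $K$, then at least $d-t$ of them are independent over $K'$.
\end{lemma}

\begin{proof}
The transcendence degree of $H_i$ over $K'(H_1,\dots,H_{i-1})$ is at most $\dim\Sigma$. These numbers sum to at least $d\dim\Sigma-t$. Keep the $H_i$ for which the number equals $\dim\Sigma$.
\end{proof}

\begin{thm}\label{thm-supersolvable}
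For every $n$ there is a constant $D(n)$ such that the following holds for all $K$ and all irreducible $\Sigma$ defined over $K$ and spanning $\PP(V^*)$. A free arrangement containing $D(n)$ members of $\Sigma$ that are independent over $K$ is supersolvable.
\end{thm}

\begin{proof}
Any $n$ independent members span $V^*$. So for $n\le2$ we may take $D(n)=n$. For $n\ge3$ take $c(n)$ to be an integer and put
\[
D(n)=\max\{nc(n)+1,\ n+2D(n-1)\}.
\]

Suppose $\cA$ were $c(n)$-almost rigid. Adjoin to $K$ the corresponding field and the exceptional points. This adds at most $nc(n)$ to the transcendence degree. By Lemma \ref{lemma-discard}, some $H\in\cA$ is a generic point of $\Sigma$ over the algebraic closure of the result. Since $\Sigma$ spans, $H$ contains no exceptional point. Since $\dim\Sigma\ge1$, it is not defined over this field. This is impossible, so Theorem \ref{thm-structure} provides a modular point $p$.

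Let $K'$ be the algebraic closure of $K(p)$. At least $2D(n-1)$ of our hyperplanes stay independent over $K'$. They miss $p$, so we may normalize their equations by $l_i(p)=1$. Let $\Sigma'\subseteq\PP((V/p)^*)$ be the closure of the set of classes $[l-l']$, where $l\ne l'$ are normalized equations of members of $\Sigma$. It is irreducible and defined over $K'$. It spans, because $\Sigma$ does.

The forms $l_{2i-1}-l_{2i}$ are images of disjoint pairs under a dominant rational map $\Sigma\times\Sigma\dashrightarrow\Sigma'$. So they are independent over $K'$. By \eqref{eqn-modular} they define hyperplanes of the free arrangement $\cA_p$. By induction $\cA_p$ is supersolvable, and hence so is $\cA$.
\end{proof}

\subsection{The Freeing Number} \text{ }

\begin{thm}\label{thm-freeing}
Let $n\ge3$ and $m=2^{n-2}$.
\begin{enumerate}[(a)]
\item Every essential arrangement $\cG$ of $d$ hyperplanes in $\C^n$ satisfies
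\[
\mu(\cG)\le\sum_{j=1}^{n-2}2\left(\frac d2\right)^{2^j}.
\]
\item If $d\ge\max\{D(n),n^2+m\}$ and $\cG$ is Zariski general, then
\[
\mu(\cG)\ge2^{1-m}\prod_{i=0}^{m-1}(d-n^2-i)\;-\;d .
\]
\item If $n=3$, $d\ge D(3)$, and $\cG$ is Zariski general, then $\mu(\cG)=\binom{d-2}{2}$.
\end{enumerate}
The bounds in (a) and (b) are both $2(d/2)^m(1+O(1/d))$.
\end{thm}

\begin{proof}
Part (a) is the familiar supersolvable completion. Choose a point $p$ on no hyperplane of $\cG$ and add all $(H\cap H')+p$. These form an essential arrangement of at most $d^2/2$ hyperplanes in $V/p$. Repeat there until the rank is two. The $j$-th stage adds at most $2(d/2)^{2^j}$ hyperplanes, and the result is supersolvable.

By Saito's criterion and Chevalley's theorem, the $d$-tuples contained in a free arrangement of at most a given size form a constructible set defined over $\Q$. So it suffices to prove the lower bounds when the members of $\cG$ are independent over $\overline{\Q}$, with $\Sigma=\PP(V^*)$. Let $\cA\supseteq\cG$ be free. By Theorem \ref{thm-supersolvable} it is supersolvable.

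For (b), choose coordinates adapted to a chain of modular points. Then the following holds for $1\le j\le n-2$. If two distinct forms of the shape $x_j+(\text{later variables})$ define hyperplanes of $\cA$, then so does their difference. The coordinate change has $n^2$ entries. So by Lemma \ref{lemma-discard}, $d-n^2$ members of $\cG$ have equations
\[
l_i=x_1+a_{i2}x_2+\dots+a_{in}x_n
\]
with algebraically independent $a_{ij}$. We call $(a_{ij})_i$ the $j$-th column.

Consider perfect binary trees $T$ of height $h\le n-2$ whose leaves carry distinct labels $i$. The two children of a vertex are unordered. We attach to $T$ a form $l_T=x_{h+1}+(\text{later variables})$ defining a hyperplane of $\cA$. For a leaf it is $l_i$. If $T$ has children $T'$ and $T''$, put
\[
l_T=(l_{T'}-l_{T''})/\rho_T ,
\]
where $\rho_T$ is the coefficient of $x_{h+1}$ in the numerator. By induction on $h$:
\begin{enumerate}[(i)]
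\item $\rho_T$ is a linear form in the $a_{i,h+1}$, $i\in T$, whose coefficients are nonzero functions of earlier columns; in particular $\rho_T\ne0$;
\item $l_T=\sum_{i\in T}w_i^Tl_i$, where the $w_i^T$ are nonzero rational functions of the columns up to $h+1$.
\end{enumerate}

Take $h=n-2$. The coefficient of $x_n$ in $l_T$ is $\sum_iw_i^Ta_{in}$. So the hyperplane determines the set of labels and all the $w_i^T$. Let $i\ne i'$ be labels whose smallest common subtree has height $h'$. If $h'=1$, then $w_i^T/w_{i'}^T=-1$. If $h'\ge2$, let $T'\ni i$ and $T''\ni i'$ be the children of that subtree. Then $w_i^T/w_{i'}^T$ equals $\rho_{T''}/\rho_{T'}$ times a function of the columns before $h'$. Here $\rho_{T'}$ and $\rho_{T''}$ are linear in disjoint sets of variables from column $h'$. So $h'$ is the last column on which the ratio depends.

We can thus recover $h'$ for every pair of labels, and this determines $T$. Distinct trees therefore give distinct hyperplanes of $\cA$. There are $2^{1-m}\prod_{i<m}(d-n^2-i)$ trees, which proves (b).

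For (c), let $p$ be a modular point of $\cA$. By Lemma \ref{lemma-discard}, $d-2$ lines of $\cG$ are independent over the algebraic closure of $\Q(p)$. Their $\binom{d-2}2$ intersection points are joined to $p$ by distinct lines of $\cA$. None of these lines belongs to $\cG$, since $\cG$ has only double points. Conversely, let $p$ be the intersection of two lines of $\cG$, and join it to the intersection points of the other $d-2$ lines. This makes $p$ modular.
\end{proof}

\begin{cor}\label{cor-not combinatorial}
For large $d$ there are two arrangements of $d$ lines with the same intersection lattice and the same Bernstein--Sato polynomial such that one has freeing number $\binom{d-2}2$ and the other has freeing number at most $2d-3$.
\end{cor}

\begin{proof}
Compare a general arrangement with the lines $y=ix+i^2$, $1\le i\le d$. Both have only double points. The Bernstein--Sato polynomial of such a generic arrangement depends only on $d$, by \cite{Walther} and \cite{MSaito}. In the second arrangement the $i$-th and $j$-th lines meet on $x=-i-j$. Adding these $2d-3$ vertical lines makes their common point modular.
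\end{proof}

So a lower bound for $\mu$ that depends only on the lattice and the Bernstein--Sato polynomial, as those of \cite{Bath} do, is at most linear in $d$ for general line arrangements, while the true value is quadratic.

\end{document}
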